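\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in,letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathscr{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Stability of large Boussinesq solitary waves]{Asymptotic stability of large solitary waves to the classical Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}

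\begin{document}

\begin{abstract}
The classical Boussinesq system is a member of the $abcd$ family of water wave models that lies outside the Hamiltonian regime $b=d$. It has a solitary wave of every supercritical speed. As the speed grows, these waves become arbitrarily tall and come exponentially close to stagnation. We prove that every sufficiently fast solitary wave is orbitally and asymptotically stable under perturbations that are small only in energy. The same holds for ordered, well separated trains of such waves traveling in either direction.

Specifically, we first show that the linearized flow decays exponentially in weighted spaces, up to changes of position and speed. The eigenvalue problem splits into a fast part, governed by a peaked limiting wave, and a slow part, governed by a renewal equation for the fluid passing through the crest. We then obtain the nonlinear result from relative energy estimates. No variational characterization of the waves is used.
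\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The wave that Russell \cite{Russell} followed along a canal was remarkable for two reasons: it kept its shape, and it survived the disturbances it met on the way. The first observation has grown into a rich existence theory that reaches waves of large amplitude. The second is a statement about stability, and for large waves it is much less well understood.

A standard setting for both questions is the $abcd$ family of Bona--Chen--Saut \cite{BCS1,BCS2},
\begin{equation}\label{abcd}
\left\{\begin{array}{l}
\eta_t+u_x+(\eta u)_x+au_{xxx}-b\eta_{xxt}=0,\\
u_t+\eta_x+uu_x+c\eta_{xxx}-du_{xxt}=0,
\end{array}\right.
\end{equation}
where $\eta$ is the surface elevation and $u$ is a horizontal velocity. For $b=d$ the system is Hamiltonian, and solitary waves can be found variationally \cite{BCL,CNS}. For $b\ne d$, Chen--Jin \cite{CJ} constructed global curves of solitary waves. One of their curves starts from the supercritical waves of the classical Boussinesq system, $(a,b,c,d)=(0,0,0,\frac13)$, and it ends either in a loss of ellipticity or in an approach to stagnation. This raises a dynamical question. Can large, nearly stagnant waves be stable when no Hamiltonian structure holds them together?

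In this paper we answer the question for the classical Boussinesq system. After multiplying $x$ and $t$ by $\sqrt3$, which does not affect speeds, it reads
\begin{equation}\label{cB}
\left\{\begin{array}{l}
\eta_t+u_x+(\eta u)_x=0,\\
u_t+\eta_x+uu_x-u_{xxt}=0.
\end{array}\right.
\end{equation}
Write $h=1+\eta$ for the total depth. Data in $H^1(\R)\times H^2(\R)$ with $\inf h>0$ give rise to a unique global solution, which is continuous in that space and keeps $h>0$. This goes back to Schonbek \cite{Schonbek} and Amick \cite{Amick}; see \cite{MTZ} for the stated regularity. The solutions conserve the energy
\begin{equation}\label{energy}
\E(\eta,u)=\int_\R\Big[h\log h-h+1+\frac12(u^2+u_x^2)\Big]\,dx .
\end{equation}
For every $\lambda>1$ there is an even solitary wave $S_\lambda=(\eta_\lambda,u_\lambda)$ of speed $\lambda$, positive and decreasing from its crest \cite{Chen}. We put $S_{-\lambda}=(\eta_\lambda,-u_\lambda)$. As $\lambda\to\infty$,
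\begin{equation}\label{crest}
\max\eta_\lambda\sim e^{1+\lambda^2/3},\qquad \min(\lambda-u_\lambda)\sim\lambda e^{-1-\lambda^2/3}.
\end{equation}
No conserved impulse is available to combine with $\E$, so the usual method of constrained minimization does not apply.

Most stability results for \eqref{abcd} concern subcritical waves in the Hamiltonian regime \cite{Angulo,CQS,CNS,HSS}. Asymptotic stability was recently proved by Maul\'en--Mu\~noz \cite{MaMu} for a range of subcritical speeds in the integrable Kaup--Broer--Kupershmidt case. For supercritical waves the closest work is that of Pego--Weinstein \cite{PW2}, who studied the linearized problem for three Boussinesq models at small amplitude, by comparison with the KdV equation. For \eqref{cB} itself, Klein--Saut \cite{KS} gave numerical evidence of asymptotic stability. We are not aware of a proof of even spectral stability for large supercritical waves of any system \eqref{abcd}. The outcome is not obvious in advance. For the Euler equations, Lin \cite{Lin} found unstable solitary waves arbitrarily close to stagnation, under a numerically supported hypothesis.

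Our main result is that \emph{there is a $\lambda_*$ such that every solitary wave of \eqref{cB} with $|\lambda|\ge\lambda_*$ is orbitally and asymptotically stable}, cf.\ Theorem \ref{thm main}. The perturbation has to be small only in the sense of the energy \eqref{energy}; no weighted or higher norm enters. The theorem also covers ordered, well separated sums of any number of these waves, and it gives convergence in energy on the whole region $|x|\ge\beta t$, where $\beta>1$ may be as close to the linear long wave speed as we like. We do not compute $\lambda_*$, and we do not settle the speeds below it. For those speeds our argument reduces nonlinear stability to a question about an ODE; see Remark \ref{rem other}.

The main step is the spectral analysis leading to Theorem \ref{thm linear}. In the limit $\lambda\to\infty$ the rescaled velocity develops a peak and the rescaled depth concentrates to a point mass. The linearized equations then have exponentially large coefficients. We remove these by passing to the displacement of the fluid particles and factoring out the translation mode, cf.\ Lemma \ref{lem crest}. Two time scales remain. On the fast scale $\lambda^{-1}$ the crest acts as a jump condition, and we exclude eigenvalues using an invariant region for a Riccati system. The slow scale $\lambda$ is the time a particle needs to cross the crest. On this scale the eigenvalue condition becomes, after normalization,
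\[
\int_0^1 2t\,\frac{1-e^{-Z(1-t)}}{Z}\,dt=0 .
\]
This is the characteristic equation of a renewal equation with a probability kernel, with the trivial root divided out. It has no root with $\re Z\ge0$. A different high-energy limit, for FPUT lattices, was treated by Herrmann--Matthies \cite{HM}.

The passage to the nonlinear problem in Section \ref{sec nonlinear} draws on several known ideas: the weighted spaces of Pego--Weinstein \cite{PW1}, the relative entropy of Dafermos \cite{Dafermos}, and the monotonicity arguments of Martel--Merle--Tsai \cite{MMT}. Mizumachi \cite{Mizumachi} showed, for lattices, that linear decay in weighted spaces can yield stability in the energy space. His method compares two rough solutions, which would cost a derivative here. We instead combine virial inequalities with a linear estimate for a truncated perturbation, in the spirit of Cuccagna--Maeda \cite{CM}. The quadratic terms that produce relative energy all contain the undifferentiated velocity. It therefore suffices to use the linear estimate in a negative Sobolev norm, where the loss of derivatives does no harm.

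\section{Linear stability of large solitary waves}\label{sec linear}

In this section $\lambda$ is large, and
\[
\ep:=\lambda^{-2},\qquad \Lambda:=\log(1/\ep),\qquad \nu_0:=\sqrt{2/3},\qquad K:=(1-\partial^2)^{-1}.
\]
Until Section \ref{subsec decay}, the symbols $\lesssim$, $O(\cdot)$ and $o(1)$ refer to $\ep\to0$ and are uniform in the spectral parameter.

\subsection{Solitary waves and relative energy}\label{subsec waves}

The profile satisfies $\eta_\lambda=u_\lambda/(\lambda-u_\lambda)$ and $\lambda u_\lambda''=\lambda u_\lambda-\frac12u_\lambda^2-\eta_\lambda$. It depends smoothly on $\lambda$. Together with its derivatives in $x$ and $\lambda$, it decays at every exponential rate less than $\sqrt{1-\ep}$. Set
\[
U:=\frac{u_\lambda}{\lambda},\qquad w:=1-U,\qquad H:=\frac{1+\eta_\lambda}{\lambda^2}=\frac\ep w,\qquad \nu:=\frac{U'}U .
\]
Then $UH=H-\ep$, $wH'=HU'$, and
\begin{equation}\label{profile}
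U''=U-\frac12U^2-UH,\qquad \nu^2=1-\frac U3-2\ep\,\frac{\log(1/w)-U}{U^2}.
\end{equation}
The next two lemmas are proved in Appendix \ref{appendix}.

\begin{lem}[Shape of large waves]\label{lem shape}
The following hold for small $\ep$.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $|\nu|\le1$ on $\R$. Where $w\ge\ep^3$, we have $|\nu|\ge\frac45$ and $H/w\le H+\frac54|H'|$.
\item For $\delta\in[\ep^3,\frac12]$ there is a unique $s(\delta)>0$ with $w(s(\delta))=\delta$. Moreover $s(\delta)\lesssim\delta$ for $\delta\ge\ep^2$, and $\int_{s(\ep^3)}^{s(1/2)}w^{-1}ds\lesssim\Lambda$.
\item Put $s_1:=s(\sqrt\ep)$, $s_2:=s(\ep)$, $s_3:=s(\ep^2)$ and $t(s):=\int_{-s_1}^sH$. Then
\[
\nu(\pm s_i)=\mp\nu_0+O(\sqrt\ep),\qquad \nu=\nu_0-t+O(\sqrt\ep)\quad\text{on }[-s_1,s_1].
\]
\end{enumerate}
\end{lem}

Given two states $W=(\eta,u)$ and $\bar W=(\bar\eta,\bar u)$ with positive depths $h$ and $\bar h$, write $(\zeta,v)=W-\bar W$. Their relative energy is $\E[W|\bar W]:=\int\en\,dx$, where
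\[
\en=\en[W|\bar W]:=\en_1+\en_2,\qquad \en_1:=h\log\frac h{\bar h}-\zeta,\qquad \en_2:=\frac12(v^2+v_x^2).
\]

\begin{lem}[Relative energy identity]\label{lem identity}
Let $W$ solve \eqref{cB}, and let $\bar W$ solve \eqref{cB} with right-hand sides $R_1,R_2$. Then
\begin{equation}\label{identity}
\en_t+\mathfrak f_x=-\frac{\bar h_x}{\bar h}\zeta v-\frac12\bar u_xv^2-\frac{R_1\zeta}{\bar h}-R_2v,
\end{equation}
where
\[
\mathfrak f:=(\bar u+v)\en_1+vK\Big(\zeta+\bar uv+\frac12v^2\Big)-\frac12\bar uv^2-\frac16v^3+v\,\partial_xKR_2 .
\]
\end{lem}

\subsection{The eigenvalue problem}\label{subsec evp}

In the frame $y=x-\lambda t$, the linearization of \eqref{cB} at $S_\lambda$ is generated by
\[
\A_\lambda\begin{pmatrix}\zeta\\ v\end{pmatrix}:=\begin{pmatrix}\partial_y\big[(\lambda-u_\lambda)\zeta-(1+\eta_\lambda)v\big]\\ \lambda\partial_yv-\partial_yK(\zeta+u_\lambda v)\end{pmatrix}.
\]
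For $0<\alpha\le\frac18$ and $l\in\mathbb Z$, define
\[
H^l_\alpha:=\{f:\ e^{\alpha y}f\in H^l(\R)\},\qquad \X^l:=H^l_\alpha\times H^{l+1}_\alpha .
\]
On $\X^l$, the operator $\A_\lambda$ is a bounded perturbation of $\operatorname{diag}((\lambda-u_\lambda)\partial_y,\lambda\partial_y)$. Since $\inf(\lambda-u_\lambda)>0$, it generates a $C_0$ group, and its domain is $\X^{l+1}$. In particular, generalized eigenfunctions belong to every $\X^l$. The profile equations give
\begin{equation}\label{kernel}
\A_\lambda S_\lambda'=0,\qquad \A_\lambda\partial_\lambda S_\lambda=-S_\lambda',\qquad \langle\E'(S_\lambda),\A_\lambda\,\cdot\,\rangle=0,
\end{equation}
where $\E'(S_\lambda)=(\log(1+\eta_\lambda),u_\lambda-u_\lambda'')$ and the pairing is that of $L^2$.

To treat eigenfunctions and Jordan chains together, we study solutions $\bv\in\X^1$ of
\begin{equation}\label{evp}
(\A_\lambda-\lambda z)\bv=-\sigma\lambda S_\lambda',\qquad \re z\ge0,\quad\sigma\in\{0,1\}.
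\end{equation}
Put $s=-y$ and write $\bv(y)=(\lambda^2\zeta(s),\lambda v(s))$. On scalar functions a prime now means $d/ds$. Thus $s<0$ lies ahead of the crest, and the fluid moves toward increasing $s$. Introduce
\begin{gather*}
\varphi:=\int_{-\infty}^s\zeta,\qquad\psi:=\int_{-\infty}^sv,\qquad \xi:=\frac\varphi H,\qquad m:=\psi-\psi'',\\
p:=K(\zeta+Uv),\qquad q:=p'+\varphi .
\end{gather*}
These functions and their derivatives are bounded by multiples of $e^{\alpha s}$. Up to scaling, $\xi$ is the displacement of the fluid particles.

The function $\bv_0:=z\bv-\sigma S_\lambda'$ solves \eqref{evp} with $\sigma=0$. We mark the quantities attached to it by a subscript $0$, so that $\psi_0=z\psi+\sigma U$, $\xi_0=z\xi+\sigma U$ and $\varphi_0=H\xi_0$. Integrating \eqref{evp} from $s=-\infty$, we find $p=\psi_0+v$ and
\begin{equation}\label{ode}
\begin{aligned}
z\varphi+w\varphi'&=H(v-\sigma U),&\qquad p'&=q-\varphi,\\
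zv+v'&=q-\varphi-\sigma U',& q'&=p-Uv .
\end{aligned}
\end{equation}
The first equation and the definition of $p$ can also be written as
\begin{equation}\label{xi v}
z\xi+w\xi'+U'\xi=v-\sigma U,\qquad v''=wv+m_0-\zeta .
\end{equation}
Since $U'''=(w-H/w)U'$ and $w\zeta=Hv-\varphi_0$, we obtain the two flux identities
\begin{align}
(U'v'-U''v)'&=U'm_0+H'\xi_0,\label{flux v}\\
(U'p'-U''p)'&=UU'\psi_0+H'(\psi_0+\xi_0).\label{flux p}
\end{align}
An integration by parts also shows that
\begin{equation}\label{pairing}
\langle\E'(S_\lambda),\bv\rangle=-\lambda^2\int_\R\big[UU'\psi+H'(\psi+\xi)\big]\,ds .
\end{equation}

Near the crest $H$ is exponentially large. The following variables vanish on the translation mode, and $H$ disappears from their equations.

\begin{lem}[Crest variables]\label{lem crest}
Define
\[
V:=v-\nu\xi,\quad P:=p-\nu\xi,\quad Q:=q-\Big(1-\frac U2\Big)\xi,\quad Y:=\xi'-\nu\xi,\quad r:=Y+\frac VU .
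\]
Then
\begin{equation}\label{algebraic}
V=\xi_0+wY,\qquad P=V+\psi_0,\qquad U'Q-U''P=U'p'-U''p,
\end{equation}
and
\begin{equation}\label{crest ode}
\begin{aligned}
zV+V'&=Q-U'r,&\qquad P'&=Q-\nu Y,\\
zr+wr'&=\frac{Q-2\nu V}U,& Q'&=P-UV-\Big(1-\frac U2\Big)Y .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
We use $w\nu+U'=\nu$ and $\nu'+\nu^2=1-\frac U2-H$. The relations \eqref{algebraic} and the equations for $P$ and $Q$ follow by substitution in \eqref{ode} and \eqref{xi v}. Next, $\psi_0'=zV+\nu\xi_0$, so that
\[
V'=P'-\psi_0'=Q-\nu Y-zV-\nu(V-wY)=Q-zV-U'r .
\]
Differentiating $V=\xi_0+wY$ and using $\xi_0'=zY+\nu\xi_0$ gives $zY+wY'=V'+\nu(Y-V)$. Since $Ur=V+UY$, it follows that
\begin{align*}
(z+w\partial_s)(Ur)&=(Q-U'r-UV')+wU'Y+U\big(V'+\nu(Y-V)\big)\\
&=Q-2\nu V+wU'r .
\end{align*}
This is the equation for $r$.
\end{proof}

We will often use the following consequence of $\re z\ge0$: if $zf+\varrho f'=F$ with $\varrho>0$, then $|f|'\le|F|/\varrho$ almost everywhere. For instance, \eqref{crest ode} implies that
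\begin{equation}\label{M}
M:=|V|+|P|+|Q|\qquad\text{satisfies}\qquad M'\lesssim M+|r|\quad\text{on }[-s_1,s_1].
\end{equation}

\subsection{Estimates away from the crest}\label{subsec outer}

\begin{lem}[Invariant region]\label{lem riccati}
For $\sigma=0$, the solutions of \eqref{evp} form a space of dimension at most one. If $\bv\ne0$ is such a solution, then on $(-\infty,-s_1]$ we have $\psi\neq0$, and $k:=v/\psi$, $n:=m/\psi$, $\iota:=w\zeta/\psi$ satisfy
\begin{equation}\label{region}
|k-1|<\frac U4+5H,\qquad |n|<\frac{5U}8+5H,\qquad|\iota|<3H .
\end{equation}
In particular $|k-1|\le0.26$ and $|n|\le0.64$ there.
\end{lem}

\begin{proof}
The vector $(\psi,v,m,w\zeta)$ solves
\[
\psi'=v,\qquad v'=\psi-m,\qquad zm+m'=Uv+\zeta,\qquad z\zeta+(w\zeta)'=(Hv)' .
\]
The coefficients converge exponentially as $s\to-\infty$. The characteristic equation of the limit is $(z+k)^2(1-k^2)=\ep k^2$.

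There is no root with $0<\re k\le\frac12$. Indeed, $f(k)=k(1-k^2)^{-1/2}$ is imaginary on the imaginary axis, and $|f'|<2$ in this strip. A root would therefore satisfy $\re k\le\re(z+k)=\sqrt\ep\,|\re f(k)|\le2\sqrt\ep\re k$. A root with $\re k\ge\frac12$ satisfies $|k^{-2}-1|\le4\ep$. By Rouch\'e's theorem on $|k-1|=\frac14$, there is exactly one such root $k_*=1+O(\ep)$, and it is simple.

By the standard theory of asymptotically constant systems \cite{Coppel}, the solutions that decay exponentially at $-\infty$ form a line. For a nonzero one,
\[
(k,n,\iota)\to\Big(k_*,\,1-k_*^2,\,\frac{\ep k_*^2}{z+k_*}\Big)\qquad\text{as }s\to-\infty.
\]
Because $|z+k_*|\ge1-O(\ep)$, the limits of $|k-1|$, $|n|$ and $|\iota|$ are at most $2\ep$. As $H\ge\ep$, \eqref{region} holds near $-\infty$.

While \eqref{region} holds, $k$ is bounded and so $\psi$ cannot vanish. Moreover
\begin{gather*}
(k-1)'=-(k+1)(k-1)-n,\qquad n'=-(z+k)n+Uk+\frac\iota w,\\
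\iota'=-\Big(\frac zw+k\Big)\iota+H'k+H(1-n).
\end{gather*}
On $(-\infty,-s_1]$ we have $H\le\sqrt\ep$, $H'>0$ and $U'\ge\frac45U$. Consider a first point where one of the inequalities \eqref{region} becomes an equality. There $|k-1|\le0.26$ and $|n|\le0.64$, and hence
\[
|k|\le\tfrac25|k|^2+\tfrac58\le\tfrac45\re k+0.26,\qquad\text{so that}\qquad |k|-\tfrac58\re k<\tfrac12 .
\]
According to which equality occurs, we get from Lemma \ref{lem shape}(a) that
\begin{align*}
|k-1|'&\le-1.74\big(\tfrac14U+5H\big)+\tfrac58U+5H<\tfrac15U\le\big(\tfrac14U+5H\big)',\\
|n|'&\le\big(|k|-\tfrac58\re k\big)U-3.7H+3H+\tfrac{15}4H'<\big(\tfrac58U+5H\big)',\\
|\iota|'&\le-2.22H+1.26H'+1.64H<3H' .
\end{align*}
Each of these is impossible at a first point of equality.
\end{proof}

\begin{lem}[Ahead of the crest]\label{lem front}
Let $\bv$ solve \eqref{evp}. Assume either that $\sigma=0$ and $\psi(-s_1)=1$, or that $\sigma=1$ and $v(-s_1)=0$. With $g(s):=e^{0.7(s+s_1)}$, we have on $(-\infty,-s_1]$
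\[
|\psi|+|v|+|v'|+|\xi|\lesssim g,\qquad|\zeta|\lesssim\frac Hwg,\qquad|\xi'|\lesssim\Lambda .
\]
\end{lem}

\begin{proof}
If $\sigma=0$, the bounds on $\psi,v,v'$ and $\zeta$ follow from Lemma \ref{lem riccati}, since $\re k>0.7$. Then Lemma \ref{lem shape}(a) gives $|\varphi|\lesssim\int_{-\infty}^s(H+H')g\lesssim Hg$, which bounds $\xi$.

If $\sigma=1$, then $v_0(-s_1)=U'(-s_1)$, and so $0<|\psi_0(-s_1)|\lesssim1$ by Lemma \ref{lem riccati}. The first case yields $|m_0|+|\xi_0|\lesssim g$. Integrating \eqref{flux v}, we find $|U'v'-U''v|\lesssim(U+H-\ep)g\lesssim Ug$. Thus $|(v/U')'|\lesssim g/U$, and
\[
|v(s)|\lesssim\int_s^{-s_1}\frac{U(s)}{U(\tilde s)}g(\tilde s)\,d\tilde s\le g(s)\int_s^{-s_1}e^{-0.1(\tilde s-s)}\,d\tilde s\lesssim g(s).
\]
The bounds on $v'$ and $\psi$ follow. Those on $\zeta$ and $\xi$ come from $w\zeta=H(v-\xi_0)$, as before.

In both cases, differentiating \eqref{xi v} gives $z\xi'+w\xi''=v'-U''\xi-\sigma U'=O(g)$. Hence $|\xi'|\lesssim\int_{-\infty}^{-s_1}g/w\lesssim\Lambda$.
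\end{proof}

\begin{lem}[Behind the crest]\label{lem back}
Let $\bv$ solve \eqref{evp}, let $i\in\{1,2\}$, and put $A:=\sigma+(|\varphi|+|v|+|p|+|q|)(s_i)$. Then
\[
|\varphi|+|v|+|p|+|q|\lesssim Ae^{s/2}\qquad\text{for }s\ge s_i .
\]
If $\sigma=0$ and $i=1$, then also $|\varphi|\lesssim(|\varphi(s_1)|+\sqrt\ep A)e^{s/2}$.
\end{lem}

\begin{proof}
Let $\bar s$ be a large constant, independent of $\ep$. By Lemma \ref{lem shape}(a), $\int_{s_i}^{\bar s}H/w\lesssim1$. Gronwall's inequality applied to \eqref{ode} therefore gives the bound on $[s_i,\bar s]$.

On $[\bar s,\infty)$ we use the norm $\|f\|=\sup e^{-(s-\bar s)/2}|f|$, which is finite for all four functions. We have
\[
(p+q)'=(p+q)-\varphi-Uv,\qquad(p-q)'=-(p-q)-\varphi+Uv .
\]
Integrate the equation for $p+q$ from $+\infty$, and those for $p-q$, $\varphi$ and $v$ from $\bar s$. With an absolute constant $C$, this gives
\begin{gather*}
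\|\varphi\|\le|\varphi(\bar s)|+C\ep(\|v\|+\sigma),\qquad \|v\|\le|v(\bar s)|+C(\|q\|+\|\varphi\|+\sigma),\\
\|p\|+\|q\|\le|(p-q)(\bar s)|+C\big(\|\varphi\|+U(\bar s)\|v\|\big).
\end{gather*}
Since $U(\bar s)\le e^{-4(\bar s-s_1)/5}$, these estimates close when $\bar s$ is large and $\ep$ is small. The last assertion follows from $|\varphi|'\le(H+\frac54|H'|)|v|$ and $H(s_1)=\sqrt\ep$.
\end{proof}

\subsection{Fast modes}\label{subsec fast}

\begin{proposition}[Nonexistence of fast modes]\label{prop fast}
For small $\ep$, problem \eqref{evp} has no nonzero solution with $\sigma=0$ and $|z|\ge\Lambda^{-2}$.
\end{proposition}

\begin{proof}
Suppose there is one, normalized by $\psi(-s_1)=1$. By Lemma \ref{lem front}, at $s=-s_1$ we have $|V|+|\xi|\lesssim1$, $M\lesssim1+|z|$ and $|r|\lesssim\Lambda$.

We first cross the crest. Set
\[
\hat r:=r-\frac Q{zU}+\frac{2\nu V}{zU^2}.
\]
Since $zV+wV'=zUV+w(Q-U'r)$, we obtain from \eqref{crest ode} that
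\[
z\hat r+w\hat r'=\frac wz\Big[-\Big(\frac QU\Big)'+\frac{2\nu}{U^2}(Q-U'r)+2V\Big(\frac\nu{U^2}\Big)'\Big].
\]
Hence $|\hat r|'\lesssim|z|^{-1}\big(|r|+(1+H)M\big)$ on $[-s_1,s_1]$. This interval has length $O(\sqrt\ep)$, and the integral of $H$ over it is $O(1)$. Using also \eqref{M}, we find that on this interval
\[
\sup|r|\lesssim\Lambda+|z|^{-1}\big(\sup M+\sqrt\ep\sup|r|\big),\qquad\sup M\lesssim1+|z|+\sqrt\ep\sup|r| .
\]
As $|z|^{-1}\le\Lambda^2$, it follows that $M\lesssim1+|z|$ and $|r|\lesssim\Lambda^2$.

Put $\vartheta:=\sqrt\ep\Lambda^2(1+|z|)$. By \eqref{crest ode} and $\xi'=Y+\nu\xi$, the functions $P$, $Q$ and $\xi$ change by $O(\vartheta)$ across the interval. So does $V$, because $V(s_1)=e^{-2zs_1}V(-s_1)+O(\vartheta)$ and $|e^{-2zs_1}-1|\le2s_1|z|$.

From now on let $k$ and $n$ denote their values at $-s_1$. By \eqref{xi v} and \eqref{ode},
\[
(z+\nu_0)\xi(-s_1)=k+O(\vartheta),\qquad q(-s_1)=zk+1-n+O(\vartheta).
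\]
We return to the original variables, using $z\psi=P-V$, and arrive at the jump conditions
\begin{equation}\label{jump}
\begin{aligned}
v(s_1)&=k\,\frac{z-\nu_0}{z+\nu_0}+O(\vartheta),&\qquad q(s_1)&=zk+1-n+O(\vartheta),\\
z\psi(s_1)&=z+O(\vartheta),&\varphi(s_1)&=O(\vartheta).
\end{aligned}
\end{equation}
Lemma \ref{lem back} now gives $|v|\lesssim(1+|z|)e^{s/2}$ and $|\varphi|\lesssim\vartheta e^{s/2}$ for $s\ge s_1$.

Next we pair the solution with its own reflection. Let
\[
D(s):=v(-s)q(s)+v'(-s)v(s)+z\psi(-s)\psi(s).
\]
From $q'=z\psi+wv$, $v'=q-\varphi-zv$ and $v''=wv+z(\psi-v')-\zeta$, we compute
\[
D'(s)=\zeta(-s)v(s)-v'(-s)\varphi(s).
\]
By Lemma \ref{lem front}, $D(s)\to0$ as $s\to\infty$, and
\[
|D(s_1)|\lesssim\int_{s_1}^\infty\Big[(1+|z|)\frac Hw+\vartheta\Big]e^{-s/5}\,ds\lesssim\vartheta .
\]
On the other hand, \eqref{jump} shows that
\[
D(s_1)=zk\Big[2+\frac{(k-1)^2}k+\frac2{z+\nu_0}-\frac{2n}{z+\nu_0}\Big]+O(\vartheta).
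\]
By Lemma \ref{lem riccati}, $|k|\ge0.74$, and the real part of the bracket is at least
\[
2-\frac{0.26^2}{0.74}-\frac{1.28}{\nu_0}>\frac13 .
\]
Therefore $|z|\lesssim\sqrt\ep\Lambda^2(1+|z|)$. For small $\ep$ this contradicts $|z|\ge\Lambda^{-2}$.
\end{proof}

\subsection{Slow modes}\label{subsec slow}

For small $z$ the variable $r$ can grow to size $1/\ep$ inside the crest. It then dominates the energy of the perturbation.

\begin{proposition}[Slow modes carry energy]\label{prop slow}
Let $\ep$ be small, and let $\bv$ solve \eqref{evp} with $\sigma=1$, $|z|\le\Lambda^{-2}$ and $v(-s_1)=0$. Then $\langle\E'(S_\lambda),\bv\rangle\ne0$.
\end{proposition}

\begin{proof}
We first compute the data entering the crest. By Lemma \ref{lem front}, $\psi_0$ and $\xi_0$ both equal $U+O(|z|g)$ on $(-\infty,-s_1]$, and $wY=O(\sqrt\ep\Lambda)$ at $-s_1$. So \eqref{algebraic} and \eqref{flux p} give, at $s=-s_1$,
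\[
V=1+o(1),\qquad P=2+o(1),\qquad U'Q-U''P=\tfrac13+o(1).
\]
At this point $U'=\nu_0+o(1)$ and $U''=\frac12+o(1)$. Since $2\nu_0^2=\frac43$, we conclude that
\begin{equation}\label{entry}
V(-s_1)=1+o(1),\qquad Q(-s_1)=2\nu_0+o(1),\qquad|r(-s_1)|\lesssim\Lambda .
\end{equation}

On $[-s_1,s_2]$ we use the variable $t$ of Lemma \ref{lem shape}(c). It ranges over $[0,T]$, where $T:=t(s_2)=2\nu_0+o(1)$. With $Z:=z/\ep$, the equation for $r$ becomes
\begin{equation}\label{r eq}
\frac{dr}{dt}+Zr=\frac F\ep,\qquad F:=\frac{Q-2\nu V}U .
\end{equation}
In particular,
\begin{equation}\label{r bound}
|r(s)|\lesssim\Lambda+\frac{t(s)}\ep\sup_{[-s_1,s]}M .
\end{equation}
By Lemma \ref{lem shape}, $t\lesssim\ep\Lambda$ on $[-s_1,-s_3]$ and $t\lesssim1$ on $[-s_3,s_2]$. Since $s_1\lesssim\sqrt\ep$, $s_2\lesssim\ep$ and $s_3\lesssim\ep^2$, we have
\[
\int_{-s_1}^{s_3}\Big(\Lambda+\frac t\ep\Big)ds=o(1),\qquad\int_{-s_1}^{s_2}\Big(\Lambda+\frac t\ep\Big)ds\lesssim1 .
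\]
Gronwall's inequality applied to \eqref{M} and \eqref{r bound} now gives $M\lesssim1$ on $[-s_1,s_2]$. It follows that
\[
\int_{-s_1}^{s_3}|r|\,ds=o(1),\qquad\int_{-s_1}^{s_2}|r|\,ds\lesssim1 .
\]
By the first of these bounds and \eqref{crest ode}, $V$ and $Q$ stay within $o(1)$ of the values \eqref{entry} on $[-s_1,s_3]$. As $\nu=\nu_0-t+o(1)$, we get $F=2t+o(1)$ there. On $[s_3,s_2]$ the function $F$ is bounded, and $t$ varies by only $O(\ep\Lambda)$. Thus
\begin{equation}\label{F}
\int_0^T|F-2t|\,dt=o(1).
\end{equation}
By the second bound and $\xi'=r-V/U+\nu\xi$, the function $\xi$ is $O(1)$ on $[-s_1,s_2]$. The same is then true of $v,p,q$ and $\psi$. Since $H(s_2)=1$, Lemma \ref{lem back} yields $|\varphi|+|\psi|\lesssim e^{s/2}$ for $s\ge s_2$.

Now suppose that the integral in \eqref{pairing} vanishes. The term $UU'\psi$ contributes $O(1)$. So does $H'(\psi+\xi)$ on $s\le-s_1$, and so does $H'\psi$ on $s\ge s_2$. The term $H'\xi=U'\varphi/w$ contributes $O(\Lambda)$ on $s\ge s_2$. On the remaining interval we integrate by parts and use $dt=H\,ds$:
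\[
\int_{-s_1}^{s_2}H'(\psi+\xi)\,ds=O(1)-\int_0^T(v+\xi')\,dt=O(1)-\int_0^Tr\,dt .
\]
Hence $\int_0^Tr\,dt=O(\Lambda)$. Solving \eqref{r eq}, we deduce that
\[
\int_0^TF(t)\,\frac{1-e^{-Z(T-t)}}Z\,dt=O(\ep\Lambda),
\]
where the quotient means $T-t$ if $Z=0$. The quotient is $O((1+|Z|)^{-1})$, and $(1+|Z|)\ep\Lambda=(\ep+|z|)\Lambda=o(1)$. In view of \eqref{F},
\begin{equation}\label{G small}
(1+|Z|)\,|G(TZ)|=o(1),\qquad\text{where}\quad G(Z):=\int_0^12t\,\frac{1-e^{-Z(1-t)}}Z\,dt .
\end{equation}

However, $G$ is entire and $G(0)=\frac13$. If $\re Z\ge0$ and $Z\ne0$, then $\re(1-e^{-Z(1-t)})>0$ for almost every $t$, so $G(Z)\ne0$. Finally, an integration by parts shows that $ZG(Z)\to1$ as $|Z|\to\infty$ in this half-plane. Therefore $(1+|Z|)|G(Z)|$ has a positive lower bound on $\re Z\ge0$, contradicting \eqref{G small}.
\end{proof}

\subsection{Exponential decay}\label{subsec decay}

We can now prove the main result of this section.

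\begin{theorem}[Linear stability]\label{thm linear}
There exists $\lambda_*>1$ such that the following hold for all $\lambda\ge\lambda_*$ and $0<\alpha\le\frac18$.
\begin{enumerate}[label=\rm(\alph*)]
\item \label{part spectrum} \textup{(Spectrum)} The only eigenvalue of $\A_\lambda$ on $\X^0$ in the closed right half-plane is $0$. Its generalized eigenspace is spanned by $S_\lambda'$ and $\partial_\lambda S_\lambda$, and $\frac d{d\lambda}\E(S_\lambda)\ne0$.
\item \label{part decay} \textup{(Decay)} The eigenvalue $0$ is isolated. Its spectral projection $\Pi_\lambda$ is bounded on every $\X^l$, and there are $C,\theta>0$, depending on $\lambda,\alpha,l$, such that
\[
\big\|e^{t\A_\lambda}(1-\Pi_\lambda)\big\|_{\X^l\to\X^l}\le Ce^{-\theta t}\qquad\text{for }t\ge0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\lambda z\ne0$ is an eigenvalue with $\re z\ge0$ and eigenfunction $\bv_0$. Proposition \ref{prop fast} gives $|z|\le\Lambda^{-2}$. By Lemma \ref{lem riccati} we may normalize $v_0(-s_1)=U'(-s_1)$. Then $\bv:=(\bv_0+S_\lambda')/z$ satisfies the hypotheses of Proposition \ref{prop slow}. But $\bv$ lies in the range of $\A_\lambda$, so $\langle\E'(S_\lambda),\bv\rangle=0$ by \eqref{kernel}. This is a contradiction.

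By Lemma \ref{lem riccati}, the kernel is spanned by $S_\lambda'$. Apply Proposition \ref{prop slow} with $z=0$ to $\lambda\partial_\lambda S_\lambda$ plus a suitable multiple of $S_\lambda'$. It gives $\frac d{d\lambda}\E(S_\lambda)\ne0$. By \eqref{kernel}, $\partial_\lambda S_\lambda$ is then not in the range of $\A_\lambda$. This proves \ref{part spectrum}.

For \ref{part decay}, write $h_\lambda=1+\eta_\lambda$ and give $\X^0$ the equivalent norm
\[
\|(\zeta,v)\|^2=\int e^{2\alpha y}\Big(\frac{\zeta^2}{h_\lambda}+v^2+v_y^2\Big)dy .
\]
It suffices to consider real functions. Take the quadratic part of \eqref{identity} about the solitary wave, and use $\lambda-u_\lambda=\lambda/h_\lambda$. For $\bv=(\zeta,v)\in\X^1$ this gives
\[
(\A_\lambda\bv,\bv)=-\alpha\int e^{2\alpha y}\Big[\lambda\Big(\frac{\zeta^2}{h_\lambda^2}+v^2+v_y^2\Big)-2vK\frac\zeta{h_\lambda}\Big]dy+(\mathscr C\bv,\bv),
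\]
where $\mathscr C$ is the self-adjoint operator with
\[
(\mathscr C\bv,\bv)=\int e^{2\alpha y}v\Big[2\alpha K\Big(\frac{\eta_\lambda\zeta}{h_\lambda}+u_\lambda v\Big)-\alpha u_\lambda v-\frac{\partial_yh_\lambda}{h_\lambda}\zeta-\frac{\partial_yu_\lambda}2v\Big]dy .
\]
Each term here contains a decaying coefficient and an undifferentiated factor $v\in H^1_\alpha$. Hence $\mathscr C$ is compact, by Rellich's theorem. The norm of $K$ on $H^0_\alpha$ is at most $(1-\alpha^2)^{-1}<\lambda$. So $\A_\lambda-\mathscr C$ is strictly dissipative, and its semigroup decays exponentially.

A compact perturbation of such a generator generates a quasi-compact semigroup. Its spectrum in the closed right half-plane then consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. Together with \ref{part spectrum}, this proves \ref{part decay} for $l=0$. For large $\mu$, the operator $\mu-\A_\lambda$ is an isomorphism $\X^{l+1}\to\X^l$ that commutes with the group. This transfers the result to every $l$.
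\end{proof}

\section{Nonlinear stability of large solitary waves and their sums}\label{sec nonlinear}

Fix speeds $\lambda_1<\dots<\lambda_J$ with $|\lambda_j|\ge\lambda_*$, and numbers $1<\beta_1<\beta<\min|\lambda_j|$. Choose $\kappa\in(0,\frac12)$ so that the profiles with nearby speeds, and their derivatives, are $O(e^{-2\kappa|x|})$. Then choose $0<\alpha\le\kappa/8$ with $(1-4\alpha^2)^{-1}<\beta_1$. Constants may now depend on all of these choices. We will also use a large parameter $R$, and only constants written $C_R$ may depend on it.

System \eqref{cB} is invariant under $(x,\eta,u)\mapsto(-x,\eta,-u)$. We state definitions and estimates for waves with $\lambda_j>0$. For $\lambda_j<0$ their mirror images are understood.

\subsection{Modulation}\label{subsec modulation}

Let $W$ be a global solution as in the introduction, and suppose that
\begin{equation}\label{data}
\E\Big[W(0)\,\Big|\,\sum_jS_{\lambda_j}(\cdot-x_j^0)\Big]\le\delta^2,\qquad x_{j+1}^0-x_j^0\ge L .
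\end{equation}
We decompose it as
\[
W=\bar W+\bv,\qquad\bar W=\sum_jS_{\mu_j(t)}(y_j),\qquad y_j=x-x_j(t),\qquad\bv=(\zeta,v),
\]
and write $\en=\en[W|\bar W]$ and $E(t)=\int\en\,dx$. Since $1\le\bar h\lesssim1$, we have $\en_1\gtrsim\min(\zeta^2,|\zeta|)$. So, as long as $E\le1$,
\begin{equation}\label{local}
\|\zeta\|_{L^1(I)}^2+\|v\|_{L^\infty(I)}^2+\|v\|_{H^1(I)}^2\lesssim\int_I\en\,dx\qquad\text{for every unit interval }I .
\end{equation}
If the parameters $x_j,\mu_j$ are changed by a small amount $\varrho$, then $\en$ changes by $O(\varrho\sqrt E+\varrho^2)$ in $L^1(\R)$.

Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and set $\chi_R=\chi(\cdot-R)$. We determine the parameters from the conditions
\begin{equation}\label{orth}
\Pi_{\lambda_j}\bw_j=0,\qquad\text{where}\quad\bw_j(t,y):=\chi_R(y)\,\bv(t,y+x_j(t)).
\end{equation}
The derivatives of $\Pi_{\lambda_j}\bw_j$ with respect to $x_j$ and $\mu_j$ are $\Pi_{\lambda_j}\chi_R(S_{\mu_j}'+\bv_x)$ and $-\Pi_{\lambda_j}\chi_R\partial_\mu S_{\mu_j}$. They are close to $S'_{\lambda_j}$ and $-\partial_\lambda S_{\lambda_j}$ when $R$ is large and then $E$ and $|\mu_j-\lambda_j|$ are small. The derivatives with respect to the other parameters are exponentially small in the separation. For $\delta$ small and $L$ large, the implicit function theorem therefore gives $C^1$ parameters satisfying \eqref{orth} and
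\[
E(0)^{1/2}+|x_j(0)-x_j^0|+|\mu_j(0)-\lambda_j|\le C_R\delta .
\]
They can be continued as long as
\begin{equation}\label{boot}
E(t)^{1/2}+\sum_j|\mu_j(t)-\lambda_j|\le\delta_1,\qquad x_{j+1}(t)-x_j(t)\ge\tfrac12\big(L+(\lambda_{j+1}-\lambda_j)t\big).
\end{equation}
Here $\delta_1$ is small, depending on $R$. Until the proof of Theorem \ref{thm main}, we work on an interval $[0,t_*]$ where \eqref{boot} holds.

Choose $\gamma>0$ so that $e^{-\alpha|x_j-x_k|}\le\omega(t):=e^{-\gamma(L+t)}$ for $j\ne k$. We will use the quantities
\begin{gather*}
\N_j^2:=\int e^{-2\alpha|y_j|}\en\,dx,\qquad\I_j^2:=\int e^{-4\alpha|y_j-R|}\en\,dx,\\
a_j:=\sup_xe^{-\kappa|y_j|/2}|v|,\qquad m_j:=|\dot\mu_j|+|\dot x_j-\mu_j| .
\end{gather*}
Thus $\N_j$ measures the perturbation near the $j$th wave, and $\I_j$ measures the part that is about to reach it. By \eqref{local},
\begin{equation}\label{aN}
a_j+\int e^{-\kappa|y_j|/2}(|\zeta|+|v|)\,dx\lesssim\N_j .
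\end{equation}
The residual of $\bar W$ in \eqref{cB} consists of modulation terms and of products of different waves. Hence
\begin{equation}\label{residual}
|R_1|+|R_2|+|KR_2|+|\partial_xKR_2|\lesssim\sum_j(m_j+\omega)e^{-\kappa|y_j|}.
\end{equation}

\begin{lem}[Weak local estimate]\label{lem weak}
If $R$ is large, and then $\delta_1$ and $1/L$ are small, then
\begin{equation}\label{m point}
m_j\le C_R(\I_j+\N_j+\omega)\le C_R(\delta_1+\omega),
\end{equation}
and
\[
\int_0^{t_*}\big(\|\bw_j\|_{\X^{-2}}^2+m_j^2\big)dt\le C_R(\delta^2+e^{-2\gamma L})+\int_0^{t_*}\big(Ce^{2\alpha R}\I_j^2+C_R\delta_1^2\N_j^2\big)dt .
\]
\end{lem}

\begin{proof}
In the variable $y=y_j$,
\begin{equation}\label{v eq}
\bv_t=\A_{\lambda_j}\bv+\mathbf m+\mathbf g,\qquad\mathbf m:=(\dot x_j-\mu_j)S_{\mu_j}'-\dot\mu_j\partial_\mu S_{\mu_j},
\end{equation}
where
\[
\mathbf g=(\dot x_j-\lambda_j)\bv_y-\partial_y\begin{pmatrix}(\bar\eta-\eta_{\lambda_j})v+(\bar u-u_{\lambda_j})\zeta+\zeta v\\ K\big[(\bar u-u_{\lambda_j})v+\frac12v^2\big]\end{pmatrix}-\mathbf r .
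\]
Here $\mathbf r=(R_1,KR_2)+\mathbf m$ obeys the bound in \eqref{residual} with $m_j$ omitted. Therefore
\begin{equation}\label{w eq}
\partial_t\bw_j=\A_{\lambda_j}\bw_j+\chi_R\mathbf m+\mathbf f,\qquad\mathbf f:=[\chi_R,\A_{\lambda_j}]\bv+\chi_R\mathbf g .
\end{equation}

The local terms of the commutator contain no derivative of $\bv$ and are supported in $[R,R+1]$. The kernel of $[\chi_R,\partial_yK]$ is $O(e^{-|y-R|-|y'-R|})$. By \eqref{local} and the embedding $L^1\subset H^{-1}$, the commutator is $O(e^{\alpha R}\I_j)$ in $\X^{-2}$. The same embedding, with $e^{\alpha y}|\chi_R|\le C_Re^{-\alpha|y|}$, gives
\[
\|\chi_R\partial_yf\|_{H^{-2}_\alpha}^2+\|\chi_R\partial_yKf\|_{H^{-1}_\alpha}^2\le C_R\sum_{i\in\mathbb Z}e^{-2\alpha|i|}\|f\|_{L^1(i,i+1)}^2 .
\]
Apply this to $\mathbf g$, using $\N_j+\|v\|_{L^\infty}\lesssim\delta_1$ and $|\dot x_j-\lambda_j|\le m_j+\delta_1$. We obtain
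\[
\|\mathbf f\|_{\X^{-2}}\le Ce^{\alpha R}\I_j+C_R\Big(\delta_1(\N_j+m_j)+\omega+\omega\sum_km_k\Big).
\]

Applying $\Pi_{\lambda_j}$ to \eqref{w eq} and using \eqref{orth}, we get $m_j\le C\|\mathbf f\|_{\X^{-2}}$. Summing over $j$ shows that $\sum m_k\le C_R(\delta_1+\omega)\le1$. After absorbing the term $C_R\delta_1m_j$, we are left with
\[
m_j+\|\mathbf f\|_{\X^{-2}}\le Ce^{\alpha R}\I_j+C_R(\delta_1\N_j+\omega).
\]
This implies \eqref{m point}. Finally, apply $1-\Pi_{\lambda_j}$ to Duhamel's formula for \eqref{w eq}. The integral estimate follows from Theorem \ref{thm linear}\ref{part decay} and Young's inequality.
\end{proof}

\subsection{Monotonicity of the relative energy}\label{subsec monotone}

\begin{lem}[Almost monotonicity]\label{lem virial}
Let $X$ be a $C^1$ function of $t$, let $\varrho\in\{2\alpha,4\alpha\}$, and put $\Psi(t,x):=(1+e^{-\varrho(x-X(t))})^{-1}$. If $\delta_1$ is small, then
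\begin{multline}\label{virial}
\frac d{dt}\int\Psi\en\,dx+\int\Psi_x\Big[\Big(\dot X-\bar u-\frac{\beta_1}{\bar h}\Big)\en_1+(\dot X-\beta_1)\en_2\Big]dx\\
\le C\sum_k\Psi(t,x_k)(a_k+m_k+\omega)\N_k ,
\end{multline}
where $C$ does not depend on $X$. The same inequality holds for $\Psi\equiv1$.
\end{lem}

\begin{proof}
Multiply \eqref{identity} by $\Psi$ and integrate. In the flux, write $\zeta=f+\bar\eta f$ with $f:=\zeta/\bar h$.

We have $\Psi_x\le\Psi\le\Psi(t,x_k)e^{\kappa|y_k|/2}$ for each $k$, and $K$ has kernel $\frac12e^{-|x-x'|}$. By \eqref{aN} and \eqref{residual}, the right-hand side of \eqref{virial} thus bounds the contribution of the right-hand side of \eqref{identity}. It also bounds the contributions of the flux terms $vK(\bar\eta f+\bar uv)$, $\frac12\bar uv^2$ and $v\partial_xKR_2$.

The term $\bar u\en_1$ is kept on the left. The cubic terms $v\en_1$, $\frac12vK(v^2)$ and $\frac16v^3$ contribute at most $C\delta_1\int\Psi_x(\en_1/\bar h+\en_2)$.

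It remains to estimate $vKf$. For small $\vartheta>0$, let $f_1=f\mathbf 1_{\{|f|\le\vartheta\}}$ and $f_2=f-f_1$. Then
\[
\frac{\en_1}{\bar h}=(1+f)\log(1+f)-f\ge\frac{f_1^2}{2(1+\vartheta)}+c_\vartheta|f_2|
\]
with $c_\vartheta>0$. Since $|\Psi_{xx}|\le4\alpha\Psi_x$, the operator $K$ is bounded on $L^1(\Psi_xdx)$, and its norm on $L^2(\Psi_xdx)$ is at most $(1-4\alpha^2)^{-1}$. Hence
\[
\int\Psi_x|vKf|\,dx\le\Big(\frac{1+\vartheta}{1-4\alpha^2}+C_\vartheta\delta_1\Big)\int\Psi_x\Big(\frac{\en_1}{\bar h}+\en_2\Big)dx .
\]
Choosing first $\vartheta$ and then $\delta_1$ small makes the total coefficient less than $\beta_1$.
\end{proof}

\subsection{Integrated local decay}\label{subsec local}

A wave is affected mainly by what lies ahead of it. This allows us to estimate the waves one at a time, starting with the fastest.

\begin{lem}[Integrated local decay]\label{lem integrated}
One can fix $R$, and then $\delta_1$, so that for $\delta$ and $1/L$ small,
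\[
\Sigma_j:=\int_0^{t_*}(\N_j^2+m_j^2)\,dt\le C_R(\delta^2+e^{-2\gamma L}),\qquad j=1,\dots,J,
\]
with $C_R$ independent of $t_*$.
\end{lem}

\begin{proof}
Let $\lambda_j>0$, and put $B_j:=\delta^2+e^{-2\gamma L}+\sum_{k>j}\Sigma_k$. If $0<\lambda_k\le\lambda_j$, then the profile equation gives
\[
\lambda_j-u_{\lambda_k}-\frac{\beta_1}{1+\eta_{\lambda_k}}\ge\frac{\lambda_k-\beta_1}{1+\eta_{\lambda_k}} .
\]
If $\lambda_k<0$, the left-hand side is at least $\lambda_j-\beta_1$. At any point, all the waves but one are exponentially small in $L$. By \eqref{boot} and \eqref{m point}, there is therefore a $c_0>0$ such that
\[
\dot x_j-\bar u-\frac{\beta_1}{\bar h}\ge c_0-C\sum_{k>j}e^{-2\kappa|y_k|},\qquad\dot x_j-\beta_1\ge c_0 .
\]

We integrate \eqref{virial} in time twice, first with $(X,\varrho)=(x_j,2\alpha)$ and then with $(X,\varrho)=(x_j+R,4\alpha)$. In both cases the waves with $k>j$ contribute $O(B_j)$, by \eqref{aN}. So do those with $k<j$, since for them $\Psi(t,x_k)\le\omega^2$. In the second case we also have $\Psi(t,x_j)\le e^{-4\alpha R}$. After an application of Young's inequality, we obtain
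\begin{align}
\int_0^{t_*}\N_j^2\,dt&\le C_RB_j+C\int_0^{t_*}(a_j^2+m_j^2)\,dt,\label{N est}\\
\int_0^{t_*}\I_j^2\,dt&\le C_RB_j+Ce^{-4\alpha R}\,\Sigma_j .\label{I est}
\end{align}

For every $\vartheta>0$ there are $C_\vartheta$ and $R_\vartheta$ such that
\begin{equation}\label{interp}
a_j\le\vartheta\N_j+C_\vartheta\|\bw_j\|_{\X^{-2}}\qquad\text{whenever }R\ge R_\vartheta .
\end{equation}
Indeed, since $\kappa/2>\alpha$, \eqref{local} bounds $e^{-\kappa|y_j|/2}|v|$ by $\vartheta\N_j$ outside a compact interval. For large $R$ we have $\chi_R=1$ near this interval, and there we interpolate $L^\infty$ between $H^1$ and $H^{-1}$.

Insert \eqref{interp} in \eqref{N est} with $\vartheta$ small and fixed. Lemma \ref{lem weak} and \eqref{I est} then give
\[
\Sigma_j\le C_RB_j+\big(Ce^{-2\alpha R}+C_R\delta_1^2\big)\Sigma_j .
\]
Fix $R$ and then $\delta_1$ so that the last coefficient is at most $\frac12$. Downward induction on $j$ proves the lemma for the waves moving to the right. Reflection gives it for the others.
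\end{proof}

\subsection{Orbital and asymptotic stability}\label{subsec main}

We now arrive at the main theorem. When $J=1$, the condition on $L$ and the term $e^{-\gamma L}$ are to be omitted.

\begin{theorem}[Stability of large waves]\label{thm main}
Let $\lambda_*$ be as in Theorem \ref{thm linear}. Let $\lambda_1<\dots<\lambda_J$ satisfy $|\lambda_j|\ge\lambda_*$, and let $1<\beta<\min|\lambda_j|$. There exist $C,\gamma,\delta_0,L_0>0$ with the following property. Suppose that $W=(\eta,u)$ solves \eqref{cB} with $W(0)\in H^1(\R)\times H^2(\R)$ and $\inf(1+\eta(0))>0$, and that \eqref{data} holds with $\delta\le\delta_0$ and $L\ge L_0$. Then there are $C^1$ functions $x_j(t)$ for which the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item \label{part orbital} \textup{(Orbital stability)} For all $t\ge0$,
\[
\E\Big[W(t)\,\Big|\,\sum_jS_{\lambda_j}(\cdot-x_j(t))\Big]^{1/2}+\sum_j|\dot x_j(t)-\lambda_j|\le C(\delta+e^{-\gamma L}).
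\]
\item \label{part asymptotic} \textup{(Asymptotic stability)} The limits $\lambda_j^+:=\lim_{t\to\infty}\dot x_j(t)$ exist, and
\[
\lim_{t\to\infty}\int_{|x|\ge\beta t}\en\Big[W(t)\,\Big|\,\sum_jS_{\lambda_j^+}(\cdot-x_j(t))\Big]\,dx=0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $R$ and $\delta_1$ as in Lemma \ref{lem integrated}. By Theorem \ref{thm linear}\ref{part spectrum}, we may take $\delta_1$ so small that $\frac d{d\mu}\E(S_\mu)\ne0$ for $|\mu-\lambda_j|\le\delta_1$. Lemma \ref{lem virial} with $\Psi\equiv1$ and Lemma \ref{lem integrated} give $E(t)\lesssim\delta^2+e^{-2\gamma L}$ on $[0,t_*]$.

To control the speeds, write \eqref{v eq} with $\mu_j$ in place of $\lambda_j$ and pair it with $\E'(S_{\mu_j})$. By \eqref{kernel}, the linear term and the multiple of $S_{\mu_j}'$ drop out. The other part of $\mathbf m$ gives $-\frac d{dt}\E(S_{\mu_j})$. The term $\mathbf g$ and the time derivative of $\E'(S_{\mu_j})$ contribute $O(m_j\N_j+\N_j^2+\omega)$. Thus
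\begin{equation}\label{speed}
\Big|\frac d{dt}\Big(\E(S_{\mu_j})+\big\langle\E'(S_{\mu_j}),\bv(t,\cdot+x_j)\big\rangle\Big)\Big|\lesssim\N_j^2+m_j^2+\omega .
\end{equation}
The pairing in \eqref{speed} is $O(\N_j)$. Integrating in time, we get $|\mu_j-\lambda_j|\lesssim\delta+e^{-\gamma L}$. By \eqref{m point}, the same bound holds for $|\dot x_j-\lambda_j|$. For $\delta_0$ small and $L_0$ large, these estimates strictly improve \eqref{boot}. So the decomposition and all the estimates hold for every $t\ge0$. Replacing $\mu_j$ by $\lambda_j$ in $\bar W$ proves \ref{part orbital}.

For \ref{part asymptotic}, let $t_1$ be large. We use \eqref{virial} on $[0,t_1]$ with $\varrho=2\alpha$ and $X(t)=(\beta-\beta_1)t_1+\beta_1t$. The bracket in \eqref{virial} is at least $-|\bar u|\en_1$, and $\int\Psi_x|\bar u|\en_1\lesssim\sum_k\Psi(t,x_k)\N_k^2$. Hence
\[
\frac12\int_{x\ge\beta t_1}\en(t_1)\,dx\le\int\Psi(0,x)\,\en(0)\,dx+C\sum_k\int_0^{t_1}\Psi(t,x_k(t))\big(\N_k^2+m_k^2+\omega^2\big)dt .
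\]
As $t_1\to\infty$, we have $\Psi\to0$ at each fixed $(t,x)$. By Lemma \ref{lem integrated} and dominated convergence, the right-hand side tends to zero. Together with the reflected estimate, this shows that
\begin{equation}\label{outside}
\int_{|x|\ge\beta t}\en\,dx\to0\qquad\text{as }t\to\infty.
\end{equation}

Since $E$ is bounded and $|x_j(t)|-\beta t\to\infty$, it follows that $\N_j+\I_j\to0$. Then $m_j\to0$ by \eqref{m point}. The right-hand side of \eqref{speed} is integrable, so $\E(S_{\mu_j})$ converges. Hence $\mu_j$ has a limit $\lambda_j^+$, which is also the limit of $\dot x_j$. Replacing $\mu_j(t)$ by $\lambda_j^+$ in \eqref{outside} completes the proof.
\end{proof}

\begin{remark}
Since $\en_1\le\zeta^2$, condition \eqref{data} holds for all perturbations that are small in $L^2\times H^1$. Conversely, the relative energy controls $v$ in $H^1$ and $\zeta$ in $L^1+L^2$. None of the constants depends on the $H^1\times H^2$ norm of the data.
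\end{remark}

\begin{remark}\label{rem other}
The size of the speeds was used only to prove Theorem \ref{thm linear}\ref{part spectrum}. Part \ref{part decay} follows from it whenever $\alpha<\sqrt{1-\lambda^{-1}}$. Thus Theorem \ref{thm main} holds for any supercritical speeds at which the conclusions of Theorem \ref{thm linear}\ref{part spectrum} are valid for all small $\alpha$.
\end{remark}

\appendix

\section{Proofs from Section \ref{subsec waves}}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem shape}]
We have $0\le(\log(1/w)-U)/U^2\lesssim1+\log(1/w)$. So \eqref{profile} gives $|\nu|\le1$, and
\begin{equation}\label{nu outer}
\nu^2=\frac23+\frac w3+O(\ep\Lambda)\qquad\text{where }w\ge\ep^3 .
\end{equation}
As $\nu_0>\frac45$, we get $|\nu|\ge\frac45$ there. Then $H/w=H+UH/w\le H+\frac54|H'|$, which proves (a).

Because $\nu(0)=0$, we must have $w(0)<\ep^3$, so $s(\delta)$ is well defined. Note that $U''=-H+O(1)$. Where $w\le\ep^3$ this gives $U''\le-\frac12\ep^{-2}$. Since $|U'|\le1$, it follows that $s(\ep^3)\le2\ep^2$. Where $\ep^3\le w\le\frac12$ we have $|w'|\ge\frac25$. These two facts prove (b).

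The first assertion of (c) follows from \eqref{nu outer}. For the second, integrate $U''=-H+O(1)$ from $-s_1$, and use $s_1\lesssim\sqrt\ep$ and $\nu=U'+O(\sqrt\ep)$.

Finally, setting $\nu=0$ in \eqref{profile} gives $\log(1/w(0))=\frac1{3\ep}+1+o(1)$, which is \eqref{crest}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem identity}]
Let $\ell=\log(h/\bar h)$. Then $\partial_t\en_1=\ell h_t-\zeta\bar h_t/\bar h$ and $h\ell_x=\zeta_x-\zeta\bar h_x/\bar h$. The two mass equations give
\[
\partial_t\en_1+(hu\ell-\bar u\zeta)_x=v\zeta_x-\frac{\bar h_x}{\bar h}\zeta v-\frac{R_1\zeta}{\bar h},
\]
and $hu\ell-\bar u\zeta=u\en_1+v\zeta$. With $B:=\zeta+\bar uv+\frac12v^2$, we have $(1-\partial_x^2)v_t+B_x=-R_2$. Multiplying by $v$ yields
\[
\partial_t\en_2+\Big(\frac12\bar uv^2+\frac13v^3-vv_{xt}\Big)_x=-v\zeta_x-\frac12\bar u_xv^2-R_2v .
\]
Add the two identities and substitute $v_{xt}=B-KB-\partial_xKR_2$.
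\end{proof}

\end{document}
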